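\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=0.9in]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Ft}{\mathbb F_2}
\newcommand{\K}{\mathbb K}
\newcommand{\PP}{\mathbb{CP}^1}
\newcommand{\Hyp}{\mathcal H}
\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\BN}{BN}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\Kh}{Kh}

\title{Rim Tori, Hyperelliptic Curves and Nonabelian Surface Corks}
\author{Claude}
\date{Autonomous unpublished manuscript}

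\begin{document}
\begin{abstract}
Rim surgery and the surface corks built from it are detected by Alexander polynomials, which see a curve on the surface only through its homology class. We show that smooth topology sees much more of the curve. Let $F\subset S^2\times S^2$ be a smooth complex curve of bidegree $(2,g+1)$, $g\ge3$. We prove that a mapping class of $F$ extends to a diffeomorphism of $S^2\times S^2$ if and only if it commutes with the hyperelliptic involution. In contrast, for even $g$ the complement of $F$ is simply connected and every mapping class extends to a homeomorphism. The obstruction is that the smooth isotopy class of a rim torus determines the traces of its curve in a family of $SL_2$ representations. As applications, we classify up to diffeomorphism an infinite family of topologically isotopic closed surfaces in $S^2\times S^2$, and we construct $4$-balls that are effective surface corks for pure braid groups and free groups. The smooth obstruction uses only Khovanov homology with coefficients mod $2$.
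\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

A surface $F$ in a simply connected $4$-manifold is \emph{primitively embedded} if its complement is simply connected. Such surfaces are very flexible in the topological category and much less so in the smooth one. The basic example is the rim surgery of Fintushel and Stern \cite{FS97}. It ties a knot into $F$ along the \emph{rim torus} $R_\gamma$, the union of the meridians of $F$ over a curve $\gamma\subset F$, and it multiplies the relative Seiberg--Witten invariant by the Alexander polynomial of the knot. Building on Gompf's infinite order corks \cite{Gom17}, Zhang \cite{Zha26} introduced \emph{surface corks} and realized infinite families of rim surgeries by twisting a single $4$-ball. The groups of twists obtained there are $\Z$ and $\Z^m$. For ordinary corks, Masuda \cite{Mas19} obtained infinite nonabelian groups, which are wreath products containing $\Z^m$ with finite index.

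These results are abelian in nature. The curve $\gamma$ enters the invariant only through the homology class of $R_\gamma$. It is natural to ask whether the smooth topology of a primitively embedded surface can see the curve itself.

A related question comes from algebraic geometry. Donaldson \cite{Don00} asked which curves on a member of a linear system are vanishing cycles, and how far the monodromy is governed by the ambient manifold. The monodromy groups on toric surfaces were studied by Cr\'etois--Lang \cite{CL19} and Salter \cite{Sal19}. Mapping classes that extend to ambient diffeomorphisms were studied by Hirose--Yasuhara \cite{HY08} and, for exotic surfaces, by Baykur--Sunukjian \cite{BS26}. In the hyperelliptic case the monodromy has infinite index, and no homological invariant can cut it out, since it does not contain the Torelli group.

Throughout the paper, $X=\PP\times\PP=S^2\times S^2$ and $F\subset X$ is a smooth complex curve of bidegree $(2,g+1)$ with $g\ge3$. It has genus $g$, and one projection to $\PP$ makes it a double branched cover. Let $\iota$ be the covering involution, and let $\Hyp$ be its centralizer in the mapping class group $\Mod(F)$.

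\begin{theorem}\label{thm:rigid}
\leavevmode
\begin{enumerate}
\item A mapping class $\psi\in\Mod(F)$ is induced by a diffeomorphism of $(X,F)$ if and only if $\psi\in\Hyp$.
\item If $g$ is even, then $F$ is primitively embedded, and every $\psi\in\Mod(F)$ is induced by a homeomorphism of $(X,F)$ that is topologically isotopic to the identity of $X$.
\end{enumerate}
\end{theorem}

Thus the smooth pair $(X,F)$ determines the hyperelliptic involution, and its smooth symmetries act on $F$ exactly as the algebraic monodromy does. The failure to extend occurs arbitrarily deep in the Johnson filtration (Corollary~\ref{cor:johnson}). The new content is the ``only if'' in (1), which we deduce from the following result. Call a curve on $F$ \emph{symmetric} if it is the preimage of an embedded arc that joins two branch points and misses the others. Write $i(\cdot,\cdot)$ for geometric intersection number.

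\begin{theorem}\label{thm:rim}
If the rim tori $R_\gamma$ and $R_{\gamma'}$ are smoothly isotopic in $X-F$, then $i(\gamma,s)=i(\gamma',s)$ for every symmetric curve $s$. In particular, up to isotopy only finitely many curves have the same rim torus.
\end{theorem}

In Section~\ref{sec:links} we associate to each $\psi\in\Mod(F)$ a closed surface $L_\psi\subset X$, consisting of $F$ and finitely many rim tori. This family can be classified completely.

\begin{theorem}\label{thm:links}
Let $g\ge4$ be even. The surfaces $L_\psi$ are all topologically isotopic, and the following are equivalent.
\begin{enumerate}
\item The pairs $(X,L_\psi)$ and $(X,L_{\psi'})$ are diffeomorphic.
\item The surfaces $L_\psi$ and $L_{\psi'}$ are smoothly isotopic.
\item $\psi'\psi^{-1}\in\Hyp$.
\end{enumerate}
\end{theorem}

Part of this family is generated by a single ball.

\begin{theorem}\label{thm:cork}
For every $m\ge2$ there are a closed surface $L\subset S^2\times S^2$, a $4$-ball $B$ meeting $L$ transversely in planar surfaces, and an embedding of the pure braid group $PB_m$ in the mapping class group of $(\partial B,\partial B\cap L)$, such that the twists by distinct braids give homeomorphic but non-diffeomorphic pairs.

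In particular, for every countable free group $G\ne1$ there is a $4$-ball that is an ambiently extendible, planar surface $G$-cork with a $G$-effective embedding.
\end{theorem}

The surfaces in Theorems~\ref{thm:links} and~\ref{thm:cork} are disconnected. We also do not decide whether rim surgery depends on more than the Alexander polynomial of the \emph{knot}; see Section~\ref{sec:further}.

The starting point of the proofs is the shape of Gompf's and Zhang's corks, which consist of an interval bundle over a $3$-manifold together with a negatively framed $2$-handle. The complement $X-F$ turns out to have a similar shape, with a nonorientable $3$-manifold and half-twisted handles. Projecting a surface to the $3$-manifold gives a class in a Bar-Natan skein module \cite{BN05,AF07}. We show that suitable functionals on this module extend over the handles, although the handles kill the fundamental group when $g$ is even.

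Several ideas come from earlier work. The invariant is modeled on a functional on the skein lasagna module of Morrison--Walker--Wedrich \cite{MWW22}, which Ren and Willis \cite{RW24} used to detect exotic manifolds with boundary. Our treatment of $2$-handles follows Manolescu--Neithalath \cite{MN22}. The analysis of the half twist adapts arguments of Rozansky \cite{Roz10} and Elias--Hogancamp \cite{EH18}, and Khovanov complexes in twisted interval bundles go back to \cite{APS04}. The idea that a torus can evaluate to an $SL_2$ trace in a Khovanov-type skein theory is taken from OpenAI's announced exotic $4$-spheres, as described in \cite{Ver26,AP26}. Nothing here depends on that announcement, or on any theorem about lasagna modules.

The paper is organized as follows. Section~\ref{sec:defs} fixes terminology. Section~\ref{sec:curve} describes $X-F$, defines the surfaces $L_\psi$, and proves the topological statements. In Section~\ref{sec:invariant} we construct the invariant, and in Section~\ref{sec:traces} we compute it on rim tori and prove Theorem~\ref{thm:rim}. Section~\ref{sec:proofs} contains the proofs of Theorems~\ref{thm:rigid}, \ref{thm:links} and~\ref{thm:cork}. Section~\ref{sec:further} gives two corollaries and some questions.

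\section{Rim Tori and Related Notions}\label{sec:defs}

Maps and isotopies are smooth unless we say otherwise. A \emph{curve} on $F$ is an essential simple closed curve. We write $\Mod^\pm(F)$ for the mapping class group including orientation-reversing classes.

\bigskip
\noindent{\bfseries Rim Tori.} Identify a tubular neighborhood $\nu(F)$ with the unit normal disk bundle. The rim torus $R_\gamma$ is the preimage of $\gamma$ in the circle bundle of some radius. Its isotopy class in $X-F$ depends only on the isotopy class of $\gamma$. By uniqueness of tubular neighborhoods, a diffeomorphism $\Theta$ of $(X,F)$ can be isotoped rel $F$ to an orthogonal bundle map on $\nu(F)$. Hence, if $\Theta$ induces $\theta\in\Mod^\pm(F)$, then
\begin{equation}\label{eq:natural}
\Theta(R_\gamma)\text{ is isotopic to }R_{\theta\gamma}\text{ in }X-F.
\end{equation}

\bigskip
\noindent{\bfseries Surface Corks.} We use the terminology of \cite{Zha26}. Let $L\subset X$ be a closed surface, and let $C\subset X$ be a compact contractible $4$-manifold whose boundary is transverse to $L$. If a diffeomorphism $f$ of $\partial C$ fixes $\partial C\cap L$ pointwise, then cutting out $(C,C\cap L)$ and regluing by $f$ gives a pair $(X_f,L)$, the \emph{twist} by $f$.

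\begin{definition}
Let $G$ be a group of such diffeomorphisms. Then $C$ is a \textbf{surface $G$-cork with a $G$-effective embedding} if all the manifolds $X_f$, $f\in G$, are diffeomorphic to $X$, and the pairs $(X_f,L)$ are pairwise homeomorphic but not diffeomorphic. It is \textbf{planar} if the components of $C\cap L$ have genus zero, and \textbf{ambiently extendible} if every $f\in G$ extends to a diffeomorphism of $C$.
\end{definition}

\section{The Hyperelliptic Curve and the Exotic Families}\label{sec:curve}

All smooth curves of the given bidegree are isotopic through such curves. We may therefore take
\[
F=\{(z,w)\in\PP\times\PP: p_1(z)w^2=p_0(z)\},
\]
where $p_0,p_1$ are coprime polynomials of degree $g+1$ with simple roots. Then $\iota(z,w)=(z,-w)$, and the $2g+2$ branch points are the roots of $p_0p_1$.

\subsection{Curves on $F$}
Choose $g+1$ disjoint arcs pairing the branch points. Their preimages $s_1,\dots,s_{g+1}$ cut $F$ into two planar halves $F^+$ and $F^-=\iota F^+$.

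\begin{lemma}\label{lem:system}
There are curves $\gamma_1,\dots,\gamma_{9g-9}$ such that:
\begin{enumerate}
\item the isotopy class of a curve is determined by its intersection numbers with the $\gamma_j$;
\item each $\gamma_j$ is either disjoint from $\iota\gamma_j$ or isotopic to it.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a pants decomposition of $F^+$. Together with its image under $\iota$ and the $s_i$, it gives a pants decomposition of $F$ in which each curve borders two different pairs of pants. For each pants curve $k$, choose a curve $k'$ in the union of these two pairs of pants with $i(k,k')=2$, and let $k''$ be its image under the Dehn twist about $k$. The curves $k,k',k''$ satisfy (1) by \cite[Expos\'es 4 and 6]{FLP}.

If $k$ is not one of the $s_i$, then $k,k',k''$ lie in one half and miss their images under $\iota$. If $k=s_i$, take an essential arc in the adjacent pair of pants of $F^+$ joining the two fixed points on $s_i$, and let $k'$ be its union with its image under $\iota$. Then $k$ and $k'$ are invariant. So is the class of $k''$, since the twist about $s_i$ commutes with $\iota$.
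\end{proof}

\begin{lemma}\label{lem:commute}
Let $\theta\in\Mod^\pm(F)$. If $\iota\theta s$ is isotopic to $\theta s$ for every symmetric curve $s$, then $\theta$ commutes with $\iota$.
\end{lemma}

\begin{proof}
The class $\theta^{-1}\iota\theta$ is nontrivial, preserves orientation, and fixes each curve of a chain of $2g$ symmetric curves. The complement of this chain is a disk. By the Alexander method \cite[Proposition~2.8]{FM12}, only two orientation-preserving classes fix each curve of the chain, namely $1$ and $\iota$.
\end{proof}

\subsection{A handle structure of $X-F$}\label{sec:handles}
Away from the branch points, the fiber of $X-F$ over $z$ is a copy of $\mathbb C^*$, with coordinate
\[
\zeta=\frac{w-\sqrt{p_0/p_1}}{w+\sqrt{p_0/p_1}}.
\]
The other choice of square root replaces $\zeta$ by $1/\zeta$. Let $P\subset\PP$ be the complement of small open disks around the branch points, and let $E$ be the part of $X-F$ over $P$. The set $N=\{|\zeta|=1\}\subset E$ is a circle bundle over $P$, and its boundary consists of $2g+2$ Klein bottles. The total space $E$ is a real line bundle over $N$, with fiber coordinate $\log|\zeta|$.

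Near a root of $p_0$, use $p_0/p_1$ as the local coordinate $z$, and put $v=1/w$. Near a root of $p_1$, use $p_1/p_0$ and put $v=w$. In both cases the removed disk is taken to be $\{|z|<\eta\}$, and $F$ has the equation $zv^2=1$. If $r_0\sqrt\eta$ is small, then
\[
\{|z|\le\eta,\ |v|\le r_0\}\subset X-F
\]
is a $2$-handle attached to $E$, with cocore $z=0$. Let $Z$ be the union of $E$ and these $2g+2$ handles. Any compact subset of $X-F$ lies in the interior of $Z$ if we first take $r_0$ large and then $\eta$ small.

On the attaching region, $\pm\zeta=(1-v\sqrt z)/(1+v\sqrt z)$, so $\log(\pm\zeta)$ is approximately $-2v\sqrt z$. The $i$th attaching circle $v=0$ is thus a one-sided curve in $\partial N$, and the attaching region projects into a M\"obius band $\cM_i\subset\partial N$ around it. As $z$ goes once around the circle, $v\sqrt z$ turns through the angle $\pi$. Consequently:

\begin{quote}
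The boundary of $k$ parallel cores, at real values of $v$, projects to the closure in $\cM_i$ of a half twist on $k$ strands. All $2g+2$ half twists have the same handedness.
\end{quote}
The second statement holds because the local holomorphic model is the same at every branch point.

Let $\gamma\subset F$ be a curve whose projection $\bar\gamma$ lies in the interior of $P$ and has only transverse double points. The rim torus $R_\gamma\subset E$ can be taken to be the union of the circles $|\zeta|=1/2$, where the square root is chosen so that $\zeta=0$ on $\gamma$. It projects onto the preimage of $\bar\gamma$ in $N$. Over each double point of $\bar\gamma$ there is a double circle, near which $R_\gamma$ is the product of $S^1$ with a crossing.

If $\gamma$ is disjoint from $\iota\gamma$, then $\bar\gamma$ is embedded, and increasing $|\zeta|$ from $1/2$ to $2$ is an isotopy from $R_\gamma$ to $R_{\iota\gamma}$. Therefore, for all the curves of Lemma~\ref{lem:system},
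\begin{equation}\label{eq:flip}
R_{\gamma_j}\text{ is isotopic to }R_{\iota\gamma_j}\text{ in }X-F.
\end{equation}

\subsection{The surfaces $L_\psi$}\label{sec:links}
For $\psi\in\Mod(F)$, let $L_\psi$ be the union of $F$ and, for each $j$, of $2^j$ copies of the rim torus $R_{\psi\gamma_j}$. The tori are placed at distinct radii less than $1/2$, chosen once and for all. Each torus lies in its own circle bundle, so $L_\psi$ is embedded and is well defined up to isotopy. The multiplicities serve only to label the curves.

\begin{proposition}\label{prop:top}
Let $g$ be even. Then $X-F$ is simply connected. Every $\psi\in\Mod(F)$ is induced by a homeomorphism of $(X,F)$ that is an orthogonal bundle map on $\nu(F)$ and is topologically isotopic to the identity. In particular, all the $L_\psi$ are topologically isotopic.
\end{proposition}

\begin{proof}
Put $n=g+1$ and $V=X-\operatorname{int}\nu(F)$. Since $F$ is smooth and $F\cdot F=4n>0$, the group $\pi_1(V)$ is abelian \cite{Nor83}. It is trivial because $[F]=(2,n)$ is primitive.

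We use Boyer's theorem \cite[Theorem~0.7 and Proposition~0.8]{Boy86} in the following form. Let $V$ be compact, simply connected and spin, with connected boundary. Let $f$ be an orientation-preserving homeomorphism of $\partial V$ that preserves the induced spin structure. Let $\Lambda$ be an isometry of $H_2(V)$ such that $f_*$, $\Lambda$ and $(\Lambda^*)^{-1}$ commute with the exact sequence
\[
0\to H_2(\partial V)\to H_2(V)\to H_2(V)^*\to H_1(\partial V)\to0.
\]
Then $f$ extends to a homeomorphism of $V$ inducing $\Lambda$.

Lift $\psi$ to an automorphism $f$ of the oriented disk bundle $\nu(F)$. A fiberwise rotation $F\to SO(2)$ changes spin structures on $\nu(F)$ by its class in $H^1(F;\Z/2)$. After composing with one, we may assume that $f$ preserves the spin structure coming from $X$.

The image of $H_2(V)$ in $H_2(X)$ is generated by $u=(2,-n)$, and $u\cdot u=-4n$. Write the map to $H_2(X)$ as $x\mapsto e(x)u$, with $e\in H_2(V)^*$ primitive. The intersection form of $V$ is $-4n\,e\otimes e$, so $H_1(\partial V)=H_2(V)^*/\langle4ne\rangle$. Its torsion subgroup is generated by the meridian, which $f$ fixes. Hence $f_*$ lifts to an automorphism $A$ of $H_2(V)^*$ with $Ae=e$. Then $\Lambda=(A^*)^{-1}$ is an isometry. By Poincar\'e duality it restricts to $f_*$ on $H_2(\partial V)=\ker e$.

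Boyer's theorem extends $f$ over $V$. The resulting homeomorphism of $X$ fixes $[F]$ and $u$, so it acts trivially on $H_2(X)$. It is therefore topologically isotopic to the identity \cite{Qui86,GGHKP}.
\end{proof}

\section{Constructing an Invariant of Surfaces}\label{sec:invariant}

In this section all skein modules and complexes are over $\Ft$, and surfaces need not be orientable.

\subsection{Surfaces in a line bundle}
Let $M$ be a compact $3$-manifold and $D\subset\partial M$ a closed $1$-manifold. The \emph{Bar-Natan module} $\BN(M;D)$ is spanned by isotopy classes of dotted surfaces in $M$ with boundary $D$, modulo the following relations.
\begin{itemize}
\item A sphere bounding a ball equals $0$ if it has no dot and $1$ if it has one dot.
\item A component with two dots gives $0$.
\item (Neck cutting.) A surface equals the sum of the two surfaces obtained by compressing it along an embedded disk and putting a dot on one of the two new disks.
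\end{itemize}
The same relations in $\Sigma\times I$ define the Bar-Natan category of a surface $\Sigma$. Gluing collars makes $\BN(M;-)$ a functor on the category of $\partial M$.

Let $E\to M$ be a real line bundle with oriented total space. A link $K\subset E|_{\partial M}$ has a diagram on $\partial M$, and the orientation tells the $0$-smoothing of a crossing from the $1$-smoothing. The cube of smoothings is a complex $[K]$ in the category of $\partial M$. We do not normalize its gradings. Applying $\BN(M;-)$ gives a complex $\BN(M;K)$.

We need the following results of Bar-Natan \cite[Theorems 1 and 4, Section 11.2]{BN05}. Reidemeister moves, Morse modifications and dots induce local chain maps, homogeneous for the homological and quantum gradings. The maps of the Reidemeister moves are homotopy equivalences. Isotopic tangle cobordisms induce homotopic maps. The usual sign ambiguity disappears over $\Ft$, and dots slide through crossings up to homotopy.

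\begin{proposition}\label{prop:class}
Fix a Morse function on $M$ with $\partial M$ as its top level. A compact dotted surface $S\subset E$ with $\partial S=K$ has a class $[S]\in H(\BN(M;K))$ with the following properties.
\begin{enumerate}
\item It is invariant under isotopy of $S$ rel boundary.
\item Extending $S$ by a link cobordism in a collar applies the corresponding chain map to $[S]$.
\item It satisfies neck cutting along a tube in $E$.
\item Suppose $S$ is closed and its projection has only double circles, each with a neighborhood $S^1\times(\text{crossing})$. Then $[S]$ is the sum of the embedded surfaces obtained by replacing each of these neighborhoods by $S^1\times(\text{a smoothing})$, in all possible ways.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $S$ in general position. Its projection misses the critical points, and its slices $K_t$ over the level surfaces form a movie of link diagrams. We build a cycle in $\BN(M_t;K_t)$, where $M_t$ is the sublevel set, starting with the empty surface. At each event of the movie we apply the local chain map. At a critical point of $M$ we extend by the product, which is possible because the diagram avoids a neighborhood of that point. The class $[S]$ is that of the final cycle. Every term of this cycle agrees with the projection of $S$ outside a small neighborhood of the singular set of the projection. Property (2) is immediate.

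For (1), take a generic isotopy. Away from the critical points of $M$ it is a sequence of Carter--Saito movie moves \cite{CS93}, exchanges of distant events, and motions of dots. Each movie move takes place over a ball, so the class is unchanged by the results quoted above. The singular set has dimension at most one, so it misses the critical points throughout the isotopy, as do the dots. The only remaining event is that a single nonsingular sheet passes through a critical point. This changes each term of the cycle by an isotopy in $M$.

For (3), isotope the tube so that a short piece of it projects to an embedded neck away from the other sheets. The relation then holds term by term.

For (4), the movie near a double circle consists of a Reidemeister II move at each local extremum, with isotopies in between. The Reidemeister II map has two components: an identity, and a saddle together with a cup or cap. These are exactly the two surfaces obtained by cut-and-paste along the U-shaped double arc. Between consecutive extrema the two smoothings of the crossing are different summands of the complex. So the choices at all extrema of one circle must agree, and each circle contributes the sum of its two smoothings.
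\end{proof}

\subsection{The half twist}\label{sec:twist}
We first work with tangles in a rectangle. Let $H_k$ be the half twist on $k$ strands whose all-$0$ smoothing is the identity braid. A crossingless $(k,k)$-tangle without circles that has $j$ through strands can be written $a\bar b$. Here $a$ and $b$ are diagrams from $j$ to $k$ points with cups but no caps, and $\bar b$ is $b$ upside down. We write $b'$ for the left--right reflection of $b$, and set
\[
d_j=(k^2-j^2)/4 .
\]
We use three standard facts.

\smallskip
\noindent(F1) Morphisms between crossingless tangles without circles have a basis of dotted disks. In the usual grading the identities have degree zero and all other basis elements have positive degree. So, by delooping and Gaussian elimination, $[H_k]$ is homotopy equivalent to a \emph{minimal} complex $C$, whose differential has entries of positive degree.

\smallskip
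\noindent(F2) Bending the boundary gives natural isomorphisms $\Hom(a\bar b,T)\cong\Hom(a,Tb)$. They and their inverses are given by composing with $b$ or $\bar b$ and then with a fixed cobordism.

\smallskip
\noindent(F3) Rotating the cups through the angle $\pi$ is an isotopy from $H_kb$ to $b'H_j$. Hence $[H_kb]$ is homotopy equivalent to $[b'H_j]$ shifted up in homological degree by $d_j$. Indeed, if the through strands point upward, then $H_kb$ has $\frac{k-j}2\cdot\frac{k+j}2=d_j$ negative crossings and $b'H_j$ has none. For $j=0$, isotopy invariance makes this equivalence natural in $b$ up to homotopy.

\begin{lemma}\label{lem:degree}
A summand of $C$ with $j$ through strands lies in homological degree at most $d_j$.
\end{lemma}

\begin{proof}
Otherwise choose an offending summand $T=a\bar b$ of $C^d$, first with $j$ maximal and then with $d$ maximal. Work modulo the morphisms that factor through sums of tangles with fewer than $j$ through strands. This ideal is preserved by composition with tangles, so (F2) holds in the quotient.

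By maximality, $C^{d+1}$ is zero in the quotient, and so the inclusion $T\to C^d$ is a chain map. It is not null-homotopic. If it were, then $\mathrm{id}_T$ would be a sum of maps factoring through the differential or through tangles with fewer through strands, and all such maps have positive degree.

By (F2) we get a chain map from $a$ to $Cb$, in homological degree $d$, that is not null-homotopic. However, every smoothing of $H_j$ other than the identity has fewer than $j$ through strands. So by (F3), $Cb$ is equivalent in the quotient to the single object $b'$ in degree $d_j<d$. This is a contradiction.
\end{proof}

Now let $\cM$ be a M\"obius band, and let $A=\Ft[x]/(x^2)$. Define a functor $\cF$ from the Bar-Natan category of $\cM$ to vector spaces. If every circle of $D$ bounds a disk, put $\cF(D)=A^{\otimes\#D}$, viewed as the span of the dotted disks bounded by $D$. Otherwise put $\cF(D)=0$. A cobordism between objects of the first kind acts by Khovanov's map if all its components are planar, and by zero otherwise. This is the usual TQFT, since a handle acts by $2x=0$.

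To check functoriality, suppose that a cobordism between objects of the first kind contains an essential circle of $\cM$. Capping off its boundary with disks gives a closed surface containing an essential loop. That component is not a sphere, so the cobordism acts by zero, as required.

Write $\cl$ for closure of tangles in $\cM$. Let $K_r=\cl(H_{2r})$, which we view as $2r$ parallel copies of a framed knot, and let $\Kh_r$ be the homology of $\cF[K_r]$. There are two kinds of cobordisms to consider. Braiding the parallel copies gives invertible cobordisms $\beta\colon K_r\to K_r$. The cobordism $\alpha\colon K_r\to K_{r+1}$ is the product cobordism together with an annulus joining two new adjacent copies. We write $\dot\alpha$ when this annulus carries a dot.

\begin{proposition}\label{prop:eps}
There are functionals $\epsilon_r\colon\Kh_r\to\Ft$ with $\epsilon_0=\mathrm{id}$ and
\[
\epsilon_r\beta=\epsilon_r,\qquad\epsilon_{r+1}\alpha=0,\qquad\epsilon_{r+1}\dot\alpha=\epsilon_r .
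\]
\end{proposition}

\begin{proof}
Take $k=2r$ and $d=r^2$. By Lemma~\ref{lem:degree}, $C$ vanishes above degree $d$. The summands of $C^d$ have no through strands, and those of $C^{d-1}$ have at most two.

\medskip
\noindent\textbf{Step 1: The definition of $\epsilon_r$.}
Let $a,c$ be crossingless matchings of $2r$ points. Every morphism $f\colon a\bar c\to C^d$ is a chain map. By (F2) and (F3), homotopy classes of such maps correspond bijectively to elements $m_f\in\Hom(a,c')$.

A morphism $a_1\bar c_1\to a\bar c$ is a sum of terms $u_1\otimes\bar u_2$, with $u_1\colon a_1\to a$ and $u_2\colon c\to c_1$. Naturality gives
\begin{equation}\label{eq:m}
m_{f\circ(u_1\otimes\bar u_2)}=u_2'\,m_f\,u_1 .
\end{equation}
The gluing of the M\"obius band reverses the order of the endpoints. So $\cF(\cl(a\bar c))=\Hom(c',a)$, and $\cl(u_1\otimes\bar u_2)$ acts by $y\mapsto u_1\,y\,u_2'$.

Let $\tau\colon\End(c')=A^{\otimes r}\to\Ft$ be the coefficient of $x^{\otimes r}$. The number $\tau(my)$ is the value of the closed surface obtained by gluing $m$ to $y$ along their common boundary. Hence $\tau(my)=\tau(ym)$.

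On a summand of $C^d$ with inclusion $f$, define $\epsilon_r(y)=\tau(m_fy)$. Let $\epsilon_r$ vanish in all other homological degrees. By \eqref{eq:m} and the symmetry of $\tau$,
\begin{equation}\label{eq:eps}
\epsilon_r\bigl(\cl(f)\,y\bigr)=\tau(m_f\,y)\qquad\text{for every }f\colon a\bar c\to C^d.
\end{equation}

\medskip
\noindent\textbf{Step 2: $\epsilon_r$ vanishes on boundaries.}
Let $T$ be a summand of $C^{d-1}$. If $T$ has no through strands, then the differential $T\to C^d$ is a null-homotopic chain map. By \eqref{eq:eps}, $\epsilon_r$ kills its image.

Suppose that $T$ has two through strands. If $\cl(T)$ has an essential circle, then $\cF(\cl T)=0$. Otherwise the two through strands lie on one circle, and the disk it bounds contains the arc between them. Let $T_0$ be obtained from $T$ by a saddle along this arc. The reverse saddle $T_0\to T$ merges two circles of the closure, so it is surjective on $\cF$. The composite $T_0\to T\to C^d$ is null-homotopic, and $T_0$ has no through strands. So \eqref{eq:eps} applies again, and $\epsilon_r$ descends to $\Kh_r$.

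\medskip
\noindent\textbf{Step 3: The top degree of $\Kh_r$.}
Let $f_c\colon c'\bar c\to C^d$ have $m_{f_c}=\mathrm{id}$. For $y\in\End(c')$, let $S_c(y)\in\Kh_r$ be the class of $\cl(f_c)\,y$. The map $f_c$ is induced by the isotopy from $c'\bar c$ to $H_{2r}c\bar c$, followed by $r$ saddles. So $S_c(y)$ is the class of the $r$ annuli $S^1\times c$ that join the parallel copies in pairs, with dots as prescribed by $y$.

By \eqref{eq:m}, any $f\colon a\bar c\to C^d$ is homotopic to $f_c\circ(m_f\otimes\mathrm{id})$. Hence the classes $S_c(y)$ span the degree $d$ part of $\Kh_r$. By \eqref{eq:eps}, $\epsilon_rS_c(y)=\tau(y)$.

Let $c,e$ be matchings, and let $m\in\Hom(e',c')$ and $y\in\Hom(c',e')$. By \eqref{eq:m}, the map $e'\bar c\to C^d$ corresponding to $m$ factors up to homotopy through both $f_c$ and $f_e$. This gives
\[
S_c(my)=S_e(ym).
\]
Take $m$ to consist of undotted disks and $y$ of dotted disks. Then $my$ and $ym$ are homogeneous and have $\tau=1$, so both equal $x^{\otimes r}$. Thus the nonzero class $S_c(x^{\otimes r})$ does not depend on $c$. Classes with fewer dots have a different quantum degree. So $\Kh_r$ is one-dimensional in the bidegree of this class, and $\epsilon_r$ is the unique nonzero functional supported in that bidegree.

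\medskip
A braid acts as a homogeneous automorphism of the finite-dimensional bigraded space $\Kh_r$. It therefore has bidegree zero and preserves $\epsilon_r$. Finally, let $c^+$ be $c$ with the new arc added. Then
\[
\alpha S_c(y)=S_{c^+}(y\otimes1),\qquad\dot\alpha S_c(y)=S_{c^+}(y\otimes x).
\]
These maps are homogeneous, so they raise homological degree by $(r+1)^2-r^2$. The remaining two identities follow.
\end{proof}

\subsection{The invariant}
We return to $P$, $N$, $E$ and $Z$ from Section~\ref{sec:handles}. Reversing the orientation of $E$ exchanges the two smoothings. All the handles have the same handedness, so we can orient $E$ so that $2r$ parallel cores of any handle are bounded by $K_r\subset E|_{\cM_i}$.

Let $x_1,\dots,x_{2g+2}\in\pi_1(P)$ be the boundary loops. Fix a field $\K$ of characteristic $2$ and a homomorphism
\begin{equation}\label{eq:rho}
\rho\colon\pi_1(P)\to SL_2(\K),\qquad\rho(x_i)^2=1\text{ for all }i.
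\end{equation}
The kernel of $\pi_1(N)\to\pi_1(P)$ is cyclic and $\pi_1(P)$ is free. So a $\pi_1$-injective torus or Klein bottle in $N$ has infinite cyclic image in $\pi_1(P)$.

\begin{definition}
For a connected closed dotted surface $S\subset N$, define $\phi(S)\in\K$ as follows.
\begin{itemize}
\item If $S$ is a sphere with exactly one dot, then $\phi(S)=1$.
\item If $S$ is an undotted $\pi_1$-injective torus or Klein bottle whose image in $\pi_1(P)$ is generated by $c$, then $\phi(S)=\tr\rho(c)$.
\item In all other cases $\phi(S)=0$.
\end{itemize}
For a disconnected surface, take the product over the components.
\end{definition}

\begin{lemma}\label{lem:phi}
The function $\phi$ descends to $\BN(N;\varnothing)$. It vanishes on any surface that contains a loop freely homotopic to an essential circle of some $\cM_i$.
\end{lemma}

\begin{proof}
Only neck cutting needs to be checked. Suppose the neck does not separate its component. That component is neither a sphere nor $\pi_1$-injective, so it has value $0$. The two dotted terms are equal, and so their sum is $0$.

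Suppose the compression gives two components, neither of them a sphere. The original component again has value $0$. So do both dotted terms, since each has a dot on a component that is not a sphere.

Suppose finally that one of the new components is a sphere. The other one is homeomorphic to the original component and agrees with it outside a disk, so it induces the same map on $\pi_1$. The relation follows by checking the cases of zero, one, and several dots on the sphere.

For the last statement, the component containing the loop is not a sphere. Suppose that it is a $\pi_1$-injective torus or Klein bottle. A power of $c$ is then conjugate to $x_i$ or $x_i^2$. As $x_i$ is part of a free basis, $c$ is conjugate to $x_i^{\pm1}$ or $x_i^{\pm2}$, and so $\rho(c)^2=1$. In characteristic $2$ we have $(\tr\rho(c))^2=\tr(\rho(c)^2)=0$.
\end{proof}

Let $D=\bigcup D_i$ with $D_i\subset\cM_i$. Define a map
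\[
\BN(N;D)\to\K\otimes\bigotimes_i\cF(D_i)
\]
as follows. If $D$ has an essential circle, the target is zero. Otherwise cut a neck next to each circle of $D$. This writes a surface as a sum of closed surfaces together with dotted disks, and we apply $\phi$ to the closed surfaces.

This map is natural for cobordisms in $\bigcup\cM_i\times I$. Between objects with no essential circle, naturality holds because $\phi$ takes the TQFT value on closed surfaces in $\cM_i\times I$; these have cyclic image in $\pi_1(N)$, so no torus or Klein bottle among them is $\pi_1$-injective. If the source has an essential circle, naturality is the last statement of Lemma~\ref{lem:phi}.

Now let $S^\circ\subset E$ be a dotted surface bounded by a copy of $K_{r_i}$ over each $\cM_i$. The map above sends $[S^\circ]$ to a class in $\K\otimes\bigotimes_i\Kh_{r_i}$. Let $\Phi_\rho(S^\circ)\in\K$ be the result of applying $\bigotimes_i\epsilon_{r_i}$ to this class. For a closed surface $S\subset E$ we have simply $\Phi_\rho(S)=\phi([S])$.

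\begin{theorem}\label{thm:invariance}
If two closed surfaces $S_0,S_1\subset E$ are isotopic in $Z$, then $\Phi_\rho(S_0)=\Phi_\rho(S_1)$.
\end{theorem}

\begin{proof}
Let $S_t$ be a generic isotopy. Except at finitely many times, $S_t$ is transverse to the cocores and meets the $i$th one in an even number $2r_i$ of points. Expand a thin neighborhood of each cocore to the whole handle, and move the intersection points to standard positions. Then $S_t$ becomes a union of parallel cores and a surface $S_t^\circ\subset E$ bounded by the links $K_{r_i}$.

As long as $S_t$ stays transverse to the cocores, $S_t^\circ$ changes only by isotopy rel boundary and by braid cobordisms in the collar. By Propositions~\ref{prop:class} and~\ref{prop:eps}, $\Phi_\rho(S_t^\circ)$ is unchanged.

At an exceptional time, a finger of the surface passes through a cocore or is withdrawn from it. The finger is a small sphere joined to the old surface by a tube, and the sphere consists of two adjacent cores and an annulus between their boundaries. So, up to braiding, the new $S^\circ$ is obtained from the old one by applying $\alpha$ and then tubing the new annulus to the old surface. Cutting the tube gives two terms. In one, the old surface has a dot and we apply $\alpha$. In the other, the old surface is undotted and we apply $\dot\alpha$. By Proposition~\ref{prop:eps}, $\Phi_\rho$ vanishes on the first term and takes the old value on the second.
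\end{proof}

\section{Rim Tori Determine Traces}\label{sec:traces}

\begin{proposition}\label{prop:trace}
For every $\rho$ as in \eqref{eq:rho}, we have $\Phi_\rho(R_\gamma)=\tr\rho(\bar\gamma)$.
\end{proposition}

\begin{proof}
By Section~\ref{sec:handles} and Proposition~\ref{prop:class}(4), $[R_\gamma]$ is the sum, over all smoothings of the double points of $\bar\gamma$, of the preimage in $N$ of the resulting circles.

The preimage of an embedded circle $c\subset P$ has $\phi=\tr\rho(c)$. If $c$ is essential, this is the definition. If $c$ is trivial, the preimage is not $\pi_1$-injective, and both sides are $0$. So $\Phi_\rho(R_\gamma)$ is the sum over all smoothings of the product of the traces of the circles.

In characteristic $2$, the identity $\tr U\tr V=\tr(UV)+\tr(UV^{-1})$ says that the product of traces of an immersed collection of loops is the sum of the corresponding products for the two smoothings of any double point. Induction on the number of double points finishes the proof.
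\end{proof}

It remains to recover intersection numbers from traces. Let $\K$ be an algebraic closure of $\overline{\mathbb F}_2((t))$. Note that $SL_2(\K)\to PGL_2(\K)$ is an isomorphism.

\begin{lemma}\label{lem:bend}
Let $s$ be a symmetric curve. There are homomorphisms $\rho_u$, for $u\in\K^*$, satisfying \eqref{eq:rho} and with the following property. For every curve $\gamma$, the trace $\tr\rho_u(\bar\gamma)$ is a Laurent polynomial in $u$. It is constant if $i(\gamma,s)=0$, and otherwise its top degree is $i(\gamma,s)$.
\end{lemma}

\begin{proof}
Choose the boundary loops so that $x_1\cdots x_{2g+2}=1$ and $\xi=x_1x_2$ encircles the arc under $s$. The group $\pi_1(P)/\langle\!\langle x_i^2\rangle\!\rangle$ is an amalgamated product $\Delta*_{\langle\xi\rangle}\Pi$. Here $\Delta=\langle x_1,x_2\rangle$ is infinite dihedral, and $\Pi$ is the free product of the order two groups generated by $x_3,\dots,x_{2g+2}$.

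Choose distinct $a_j\in\overline{\mathbb F}_2$, and let $x_j$, for $j\ge3$, act by the M\"obius involution
\[
z\mapsto a_j+\frac{t}{z-a_j}.
\]
This maps the complement of the disk $\{|z-a_j|<1\}$ into that disk. The disks are disjoint and do not contain $\infty$, so by ping-pong we get an embedding $\Pi\subset SL_2(\K)$. The element $\xi$ has infinite order, so it is diagonalizable. Conjugate so that $\xi=\operatorname{diag}(\lambda,\lambda^{-1})$.

We claim that no $h\in\Pi-\langle\xi\rangle$ is upper triangular. If $h$ is upper triangular, then $\langle h,\xi\rangle$ is a solvable subgroup of the virtually free group $\Pi$, so it is virtually cyclic. Hence $h\xi^mh^{-1}=\xi^{\pm m}$ for some $m>0$. But $\xi^{-1}=x_3\cdots x_{2g+2}$ is a cyclically reduced word in at least three distinct letters. So $\xi^m$ is not conjugate to its inverse, and its centralizer is $\langle\xi\rangle$. This proves the claim.

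Extend the embedding of $\Pi$ by
\[
\rho_u(x_1)=\begin{pmatrix}0&u\\u^{-1}&0\end{pmatrix},\qquad\rho_u(x_2)=\rho_u(x_1)\,\xi .
\]
Both matrices are involutions, so $\rho_u$ satisfies \eqref{eq:rho}.

Put $\gamma$ in minimal position with $s$, and let $k=i(\gamma,s)$. If $k=0$, then $\bar\gamma$ is conjugate into $\Pi$ and its trace is constant. Otherwise $\bar\gamma$ is conjugate to
\[
x_1\xi^{m_1}h_1\cdots x_1\xi^{m_k}h_k,\qquad h_j\in\Pi .
\]
The factors $x_1\xi^{m_j}$ come from the crossings of an annulus around $s$, and the $h_j$ come from the arcs outside it. No $h_j$ lies in $\langle\xi\rangle$, since otherwise the corresponding arc could be homotoped into the boundary of the annulus, contradicting minimality. The trace has degree at most $k$ in $u$. The coefficient of $u^k$ is $\prod_j\lambda^{-m_j}(h_j)_{21}$, which is nonzero by the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rim}]
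An isotopy from $R_\gamma$ to $R_{\gamma'}$ in $X-F$ has compact track. Choose $Z$ to contain this track, with both tori in $E$. By Theorem~\ref{thm:invariance} and Proposition~\ref{prop:trace}, we have $\tr\rho(\bar\gamma)=\tr\rho(\bar\gamma')$ for all $\rho$ satisfying \eqref{eq:rho}. Since $\K$ is infinite, Lemma~\ref{lem:bend} gives $i(\gamma,s)=i(\gamma',s)$.

A chain of $2g$ symmetric curves fills $F$, and only finitely many curves have given intersection numbers with a filling system. This proves the last statement.
\end{proof}

\section{Rigidity and the Surface Cork}\label{sec:proofs}

\subsection{Extendable mapping classes}
We prove the obstruction in a form that allows the orientation of $F$ to be reversed.

\begin{proposition}\label{prop:commutes}
If $\theta\in\Mod^\pm(F)$ is induced by a diffeomorphism of $(X,F)$, then $\theta$ commutes with $\iota$.
\end{proposition}

\begin{proof}
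By \eqref{eq:natural} and \eqref{eq:flip}, the tori $R_{\theta\gamma_j}$ and $R_{\theta\iota\gamma_j}$ are isotopic in $X-F$. Let $s$ be a symmetric curve. By Theorem~\ref{thm:rim},
\[
i(\gamma_j,\theta^{-1}s)=i(\theta\gamma_j,s)=i(\theta\iota\gamma_j,s)=i(\gamma_j,\iota\theta^{-1}s)
\]
for all $j$. By Lemma~\ref{lem:system}, $\iota\theta^{-1}s$ is isotopic to $\theta^{-1}s$. Now apply Lemma~\ref{lem:commute} to $\theta^{-1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rigid}]
Part (2) is Proposition~\ref{prop:top}, and the ``only if'' in (1) is Proposition~\ref{prop:commutes}. Conversely, the monodromy group of the family of smooth curves of bidegree $(2,g+1)$ is $\Hyp$ \cite{CL19}. By isotopy extension, every element of $\Hyp$ is induced by a diffeomorphism of $(X,F)$ that is isotopic to the identity of $X$.
\end{proof}

\subsection{Classifying the surfaces $L_\psi$}
\begin{proof}[Proof of Theorem~\ref{thm:links}]
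The surfaces are topologically isotopic by Proposition~\ref{prop:top}. If (3) holds, realize $\psi'\psi^{-1}$ by an ambient isotopy as above, ending in an orthogonal bundle map on $\nu(F)$. It carries $L_\psi$ to $L_{\psi'}$. So (3) implies (2), which implies (1).

Suppose that $\Theta\colon(X,L_\psi)\to(X,L_{\psi'})$ is a diffeomorphism. It preserves $F$, the only component that is not a torus. The induced class $\theta$ commutes with $\iota$ by Proposition~\ref{prop:commutes}.

For a curve $\gamma$, let $I(\gamma)$ be the function $s\mapsto i(\gamma,s)$ on symmetric curves. If $\Theta$ takes a copy of $R_{\psi\gamma_j}$ to a copy of $R_{\psi'\gamma_l}$, then $I(\theta\psi\gamma_j)=I(\psi'\gamma_l)$, by \eqref{eq:natural} and Theorem~\ref{thm:rim}. Counting components, we get for every function $I$ that
\[
\sum_{j\,:\,I(\theta\psi\gamma_j)=I}2^j=\sum_{l\,:\,I(\psi'\gamma_l)=I}2^l .
\]
The two index sets must be equal, so $I(\theta\psi\gamma_j)=I(\psi'\gamma_j)$ for every $j$. By Lemma~\ref{lem:system}, $\psi^{-1}\theta^{-1}s$ is isotopic to $\psi'^{-1}s$ for every symmetric $s$. So $\psi'\psi^{-1}\theta^{-1}$ fixes all symmetric curves, and it commutes with $\iota$ by Lemma~\ref{lem:commute}. Hence so does $\psi'\psi^{-1}$.
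\end{proof}

\subsection{Constructing the ball}
\begin{proof}[Proof of Theorem~\ref{thm:cork}]
Choose an even $g\ge4$ with $g>m$, and let $L=L_{\mathrm{id}}$. Let $Q\subset\operatorname{int}F^+$ be a disk with $m$ holes whose inner boundary circles are parallel to $s_1,\dots,s_m$. Its mapping class group rel boundary is $PB_m\times\Z^m$, where $\Z^m$ is generated by the twists about the inner boundary circles. We regard $PB_m$ as a subgroup of it.

\medskip
\noindent\textbf{Step 1: No nontrivial braid lies in $\Hyp$.}
Suppose that $\psi\in PB_m$ commutes with $\iota$. It fixes every curve in $F^-$, and hence every curve in $F^+$. So it is trivial in the pure mapping class group of the sphere with $g+1$ punctures obtained by capping off $F^+$. At least two of these punctures lie outside the disk bounded by the outer boundary of $Q$. Therefore $PB_m$ injects into that group \cite[Theorem~3.18]{FM12}, and $\psi=1$.

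\medskip
\noindent\textbf{Step 2: The ball.}
An orthogonal trivialization of $\nu(F)|_Q$ embeds the $1$-handlebody $Q\times D^2$ in $X$. Let $\widehat Q$ be the disk obtained by filling in the holes of $Q$, and choose any embedding of the ball $\widehat Q\times D^2$ in $X$ with the same orientation. Since $X$ is simply connected, the two embeddings of $Q\times D^2$ are isotopic, up to a framing ambiguity in $\pi_1SO(3)$ on each $1$-handle. Changing the trivialization removes this ambiguity. So we may assume that our embedding extends to $\widehat Q\times D^2$.

Choose $p\in D^2$ with $|p|=3/4$. The $m$ disks $(\text{hole})\times\{p\}$ are disjoint, and their boundaries miss $L$. Perturb them rel boundary to be transverse to $L$, and attach thin neighborhoods of them to $Q\times D^2$ as $2$-handles. These cancel the $1$-handles, so the result is a $4$-ball $B$.

Isotope the $\gamma_j$ so that they are transverse to $\partial Q$ and none of them is contained in $Q$. Then $B\cap L$ consists of the planar surface $Q$, of annuli over the arcs $\gamma_j\cap Q$, and of disks parallel to the cocores.

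\medskip
\noindent\textbf{Step 3: The twists.}
Represent $\psi\in PB_m$ by a diffeomorphism of $Q$ that is the identity near $\partial Q$. Let $f_\psi$ equal $\psi\times\mathrm{id}$ on $Q\times\partial D^2\subset\partial B$ and the identity on the rest of $\partial B$. Its support misses $L$. It extends over $B$ by $\psi\times\mathrm{id}$ on $Q\times D^2$ and by the identity on the $2$-handles. This extension, together with the identity outside $B$, is a diffeomorphism
\[
(X_{f_\psi},L)\cong(X,L_\psi).
\]
By Step 1 and Theorem~\ref{thm:links}, these pairs are homeomorphic and pairwise non-diffeomorphic. In particular, distinct braids give distinct mapping classes of $(\partial B,\partial B\cap L)$.

Finally, every countable free group $G$ embeds in $PB_3$. Choosing a representative for each free generator realizes $G$ as a group of diffeomorphisms of $\partial B$.
\end{proof}

\section{Further Results and Questions}\label{sec:further}

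Theorem~\ref{thm:rigid} shows that the difference between the two categories cannot be seen in any proper quotient of the mapping class group.

\begin{corollary}\label{cor:johnson}
Let $g\ge4$ be even. Every nontrivial normal subgroup of $\Mod(F)$, and in particular every term of the Johnson filtration, contains a class that extends to a homeomorphism of $(X,F)$ but not to a diffeomorphism.
\end{corollary}

\begin{proof}
A normal subgroup contained in $\Hyp$ commutes with every conjugate of $\iota$, and hence with the normal closure of $\iota$. For $g\ge3$, a nontrivial normal subgroup of $\Mod(F)$ has trivial centralizer \cite{Iva92}. So a normal subgroup contained in $\Hyp$ is trivial, and Theorem~\ref{thm:rigid} applies.
\end{proof}

It also shows that the hyperelliptic restriction on vanishing cycles is already a smooth one.

\begin{corollary}
Suppose that a curve $\gamma\subset F$ bounds a smooth disk in $X$ whose interior misses $F$ and whose framing is $\pm1$ relative to $F$. Then $\iota\gamma$ is isotopic to $\gamma$.
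\end{corollary}

\begin{proof}
A neighborhood of the disk is a ball that meets $F$ in a pushed-in Hopf band with core $\gamma$. So the Dehn twist about $\gamma$ extends to a diffeomorphism of $(X,F)$ \cite{HY08}. By Theorem~\ref{thm:rigid} the twist commutes with $\iota$.
\end{proof}

Our invariant requires the complement to be a line bundle with twisted $2$-handles attached. Rim surgery inserts the product of a circle and a knot exterior, and we do not know how to extend the invariant over this piece. The ordinary Khovanov maps of surfaces are insensitive to rim surgery \cite{RZ26}, so the following remains a natural test.

\begin{question}
Does rim surgery on $F$ along a nontrivial knot with Alexander polynomial one change the diffeomorphism type of $(X,F)$?
\end{question}

\begin{question}
Is there an effective surface cork for the full pure braid group with $L$ connected and primitively embedded?
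\end{question}

\begin{question}
Blow up $F\cdot F$ points of $F$, and form the fiber sum of two copies of the resulting manifold using $\psi\in\Mod(F)$. Does the diffeomorphism type of this closed $4$-manifold determine the double coset $\Hyp\psi\Hyp$ up to finite ambiguity?
\end{question}

\begin{thebibliography}{GGHKP}
\bibitem[AP26]{AP26} A. Akhmedov and B. D. Park, \emph{Homotopy four-spheres, projective planes and circle surgery}, arXiv:2612.08655.
\bibitem[AF07]{AF07} M. Asaeda and C. Frohman, \emph{A note on the Bar-Natan skein module}, Internat. J. Math. 18 (2007).
\bibitem[APS04]{APS04} M. Asaeda, J. Przytycki and A. Sikora, \emph{Categorification of the Kauffman bracket skein module of $I$-bundles over surfaces}, Algebr. Geom. Topol. 4 (2004).
\bibitem[BN05]{BN05} D. Bar-Natan, \emph{Khovanov's homology for tangles and cobordisms}, Geom. Topol. 9 (2005).
\bibitem[BS26]{BS26} R. \.I. Baykur and N. Sunukjian, \emph{Exotic knottings and symmetries of surfaces in 4-manifolds}, arXiv:2607.27751.
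\bibitem[Boy86]{Boy86} S. Boyer, \emph{Simply-connected 4-manifolds with a given boundary}, Trans. Amer. Math. Soc. 298 (1986).
\bibitem[CS93]{CS93} J. S. Carter and M. Saito, \emph{Reidemeister moves for surface isotopies and their interpretation as moves to movies}, J. Knot Theory Ramifications 2 (1993).
\bibitem[CL19]{CL19} R. Cr\'etois and L. Lang, \emph{The vanishing cycles of curves in toric surfaces II}, J. Topol. Anal. 11 (2019).
\bibitem[Don00]{Don00} S. K. Donaldson, \emph{Polynomials, vanishing cycles and Floer homology}, in Mathematics: Frontiers and Perspectives, Amer. Math. Soc., 2000.
\bibitem[EH18]{EH18} B. Elias and M. Hogancamp, \emph{Categorical diagonalization of full twists}, arXiv:1801.00191.
\bibitem[FM12]{FM12} B. Farb and D. Margalit, \emph{A Primer on Mapping Class Groups}, Princeton Univ. Press, 2012.
\bibitem[FLP]{FLP} A. Fathi, F. Laudenbach and V. Po\'enaru, \emph{Thurston's Work on Surfaces}, Princeton Univ. Press, 2012.
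\bibitem[FS97]{FS97} R. Fintushel and R. Stern, \emph{Surfaces in 4-manifolds}, Math. Res. Lett. 4 (1997).
\bibitem[GGHKP]{GGHKP} D. Gabai, D. Gay, D. Hartman, V. Krushkal and M. Powell, \emph{Pseudo-isotopies of simply connected 4-manifolds}, arXiv:2311.11196.
\bibitem[Gom17]{Gom17} R. Gompf, \emph{Infinite order corks}, Geom. Topol. 21 (2017).
\bibitem[HY08]{HY08} S. Hirose and A. Yasuhara, \emph{Surfaces in 4-manifolds and their mapping class groups}, Topology 47 (2008).
\bibitem[Iva92]{Iva92} N. Ivanov, \emph{Subgroups of Teichm\"uller Modular Groups}, Amer. Math. Soc., 1992.
\bibitem[MN22]{MN22} C. Manolescu and I. Neithalath, \emph{Skein lasagna modules for 2-handlebodies}, J. Reine Angew. Math. 788 (2022).
\bibitem[Mas19]{Mas19} H. Masuda, \emph{Infinite nonabelian corks}, arXiv:1904.09541.
\bibitem[MWW22]{MWW22} S. Morrison, K. Walker and P. Wedrich, \emph{Invariants of 4-manifolds from Khovanov--Rozansky link homology}, Geom. Topol. 26 (2022).
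\bibitem[Nor83]{Nor83} M. Nori, \emph{Zariski's conjecture and related problems}, Ann. Sci. \'Ec. Norm. Sup\'er. 16 (1983).
\bibitem[Qui86]{Qui86} F. Quinn, \emph{Isotopy of 4-manifolds}, J. Differential Geom. 24 (1986).
\bibitem[RW24]{RW24} Q. Ren and M. Willis, \emph{Khovanov homology and exotic 4-manifolds}, arXiv:2402.10452.
\bibitem[RZ26]{RZ26} Q. Ren and F.-R. Zhan, \emph{Insensitivity of Khovanov homology under rim surgery}, arXiv:2607.25302.
\bibitem[Roz10]{Roz10} L. Rozansky, \emph{A categorification of the stable $SU(2)$ Witten--Reshetikhin--Turaev invariant of links in $S^2\times S^1$}, arXiv:1011.1958.
\bibitem[Sal19]{Sal19} N. Salter, \emph{Monodromy and vanishing cycles in toric surfaces}, Invent. Math. 216 (2019).
\bibitem[Ver26]{Ver26} A. Verjovsky, \emph{Conditional consequences of the proposed exotic four-spheres for four-manifolds and solenoids}, arXiv:2612.09805.
\bibitem[Zha26]{Zha26} C. Zhang, \emph{Exotic surfaces in 4-manifolds and surface corks}, arXiv:2604.27545.
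\end{thebibliography}

\end{document}
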